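\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Oscillation theorem and multiplicity bound for all eigenvalues of
two dimensional magnetic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\rd}{{\rm d}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\supp}{{\rm supp}\,}

\begin{document}
\maketitle

\begin{abstract}
We extend the Courant-Cheng theorem on zeros and multiplicities to magnetic
Schr\"odinger operators on a surface of genus $g$, with arbitrary metric and
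potential. Let $2\pi\Phi$ be the total variation of the magnetic field.
The orders $k_j$ of the zeros of an $n$-th eigenfunction satisfy
$\sum_j(k_j-1)\le n-2+2g+[\Phi]$, and this bound is attained for every $n$.
The multiplicity of the $n$-th eigenvalue is at most $2n+4g-1+2[\Phi]$.
The results also hold in the plane, where Aharonov-Bohm fluxes are allowed.
The proof rests on a Sturm oscillation theorem for complex eigenvectors
of arbitrary Hermitian matrices.
\end{abstract}

\medskip\noindent
{\it Running title:} Magnetic Oscillation Theorem.

\section{Introduction}

Let $M$ be a closed oriented Riemannian surface of genus $g$ and let
$$
	H=\nabla^*\nabla+V
$$
be a magnetic Schr\"odinger operator on a Hermitian line bundle over $M$.
Locally $\nabla=\rd+iA$ with a real one-form $A$, and $B=\rd A$ is the
magnetic field. The eigenvalues are $\lambda_1\le\lambda_2\le\ldots$, and
$$
	\Phi:=\frac1{2\pi}\int_M|B|
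$$
is the number of flux quanta, counted without sign. Open surfaces, such as
$\bR^2$, will be included in Section \ref{sec:def}.

Two classical theorems limit the degeneracy of such operators.
The first one applies when there is no vector potential. By Courant's theorem a
real eigenfunction belonging to $\lambda_n$ has at most $n$ nodal domains.
Cheng \cite{Ch} combined this with the topology of the surface to bound the
vanishing order of eigenfunctions, and hence the multiplicity. In the form given by
Besson \cite{Be} the result is
\begin{equation}
	{\rm mult}(\lambda_n)\le 2n+4g-1
\label{besson}
\end{equation}
for every metric and every $V$; see \cite{Na, Ko, CLZ} for later developments.
The second one is the Aharonov-Casher theorem \cite{AC}. It allows a magnetic field,
but only the potentials $V=\pm B$ of the Pauli operator, and it
counts the ground states by the flux. Erd\H os and Vougalter \cite{EV} showed
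that on $\bR^2$ it suffices to assume that the field has finite total
variation (see \cite{RS} for infinite flux).

\medskip

We study two questions that connect these theorems:

\medskip

(i) What replaces Courant's theorem for complex eigenfunctions, which
typically vanish at isolated points and have no nodal domains?

\medskip

(ii) Does the total variation of the field control the degeneracy of every
eigenvalue, for every potential?

\medskip

Our answer to (i) is the inequality
\begin{equation}
	\sum_{j=1}^r(k_j-1)\le n-2+2g+\Phi \; ,
\label{intro1}
\end{equation}
valid whenever an eigenfunction belonging to $\lambda_n$ vanishes to orders
$k_1,\ldots,k_r$ at $r\ge1$ distinct points (Theorem \ref{main}).
Without a vector potential this is what Courant's theorem and Euler's formula give.
Thus one flux quantum has the same effect as one step up in the spectrum.
On the sphere, (\ref{intro1}) cannot be improved for any $n$ and
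any value $[\Phi]\ge1$ of the integer part of $\Phi$ (Proposition \ref{sharp}).
The answer to (ii) follows from it (Corollary \ref{mult}):
\begin{equation}
	{\rm mult}(\lambda_n)\le 2n+4g-1+2[\Phi] \; .
\label{intro2}
\end{equation}
For $\Phi=0$ this is (\ref{besson}), now for all flat connections.

\medskip

Earlier work on magnetic multiplicities concerns the ground state.
Colin de Verdi\`ere and Torki \cite{CT} conjectured that its multiplicity is
controlled by $\int|B|$; see also \cite{BCC}. Erd\H os \cite{E1} proved such a
bound with constants depending on the geometry of $M$, and he asked
in \cite[Section 2.3]{E2} for constants depending only on the genus.
The case $n=1$ of (\ref{intro2}) is a bound of this kind.
If the field vanishes and all circulations are half-integers, then
the operator is essentially real and nodal lines exist. This case was
treated by Helffer, M. and T. Hoffmann-Ostenhof and Owen \cite{HHOO}.
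Our main concern is the excited states of a truly complex operator, for which
we know of no earlier bound that is uniform in $V$. To show that a state is not a
ground state, one trial function of lower energy suffices.
For (\ref{intro1}) we need a whole space of them, with the optimal dimension.

\medskip

The main tool is a theorem in linear algebra. Let $\psi$ be an eigenvector,
with no zero entry, for the $n$-th eigenvalue of a Hermitian matrix $K$.
Suppose that the eigenvalue is simple and that the graph of $K$ is connected,
with $\beta$ independent cycles. We prove (Theorem \ref{sturm}) that
\begin{equation}
	n-1\le\frac1\pi\sum_{{\rm edges}\;\{x,y\}}
	\big|\arg(-\bar\psi_xK_{xy}\psi_y)\big|\le n-1+\beta \; .
\label{intro3}
\end{equation}
For real $K$ with nonpositive off-diagonal entries the middle term is the
number of sign changes of $\psi$. Then
(\ref{intro3}) is Sturm's theorem for a path, Fiedler's theorem \cite{F} for a
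tree and Berkolaiko's theorem \cite{B1, B2} in general.
Magnetic perturbations have been used to study this real count
\cite{B2, AG, ABG}, but we have not found the complex
inequality in the literature.

The passage from surfaces to graphs is based on the ground state transformation
\begin{equation}
	\big(u\psi,(H-\lambda)u\psi\big)=\int|\psi|^2\Big(|\rd u|^2
	+2\big\langle\alpha,\im(\bar u\,\rd u)\big\rangle\Big),
	\qquad \alpha:=\im\frac{\nabla\psi}{\psi} \; ,
\label{intro4}
\end{equation}
where $H\psi=\lambda\psi$. The curves on which $\alpha$ vanishes are the lines of
constant phase. They leave or enter a vortex of order $k$ with total transverse
measure $2\pi k$. Since $\rd\alpha=B$, the field can absorb at most
$2\pi\Phi$ of this measure, and the remaining lines run from one zero to another.
We take $u$ constant along these lines. Then (\ref{intro4}) is bounded by a
quadratic form on a graph, whose negative directions are counted by (\ref{intro3}).

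\medskip

We do not know the best coefficient of $\Phi$ in (\ref{intro2}).
The Aharonov-Casher zero modes on the sphere have multiplicity $\Phi+1$ if $B\ge0$,
so it lies between 1 and 2. This suggests

\begin{conjecture}
On the sphere, ${\rm mult}(\lambda_1)\le\Phi+1$ for every metric,
magnetic field and potential.
\end{conjecture}

By (\ref{intro2}) this is true for $\Phi<1$. The general case is not
settled here.

\section{Oscillation theorem on graphs}

\subsection{Hermitian matrices}

Let $K$ be a Hermitian $N\times N$ matrix. Its graph has the vertices $1,\ldots,N$,
and $x\ne y$ are joined by an edge if $K_{xy}\neq0$. We assume that the graph
is connected, with $E$ edges, and we set $\beta:=E-N+1$.
Let $n_-(K)$ be the number of negative eigenvalues and $n_0(K)$ the dimension
of the kernel. For $\psi\in\bC^N$ with no zero entry we define the
{\it total phase variation}
$$
	\Theta(K,\psi):=\sum_{{\rm edges}\;\{x,y\}}|\arg c_{xy}| \; ,
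	\qquad c_{xy}:=-\bar\psi_xK_{xy}\psi_y \; ,
$$
where $|\arg c|\in[0,\pi]$ and every edge is counted once.

\begin{theorem}\label{sturm}
If $K\psi=0$ and $\psi$ has no zero entry, then
\begin{equation}
	n_-(K)+n_0(K)-1\le\frac1\pi\,\Theta(K,\psi)\le n_-(K)+\beta \; .
\label{sturmeq}
\end{equation}
\end{theorem}

{\it Proof.} Step 1.
We write $n(K):=n_-(K)+n_0(K)$. Since $n(-K)=N-n_-(K)$ and
$\Theta(-K,\psi)=\pi E-\Theta(K,\psi)$, the second inequality for $K$ is the
first one for $-K$. So we have to prove
\begin{equation}
	\Theta(K,\psi)\ge\pi\big(n(K)-1\big) \; .
\label{claim}
\end{equation}
We use induction on $E$. If $E=0$, then $N=1$ and both sides vanish.
Replacing $K_{xy}$ by $\bar\psi_xK_{xy}\psi_y$ is a congruence, so we may
assume, whenever it is convenient, that $\psi=\one:=(1,\ldots,1)$.

\medskip

Step 2. We prove (\ref{claim}) when $c:=c_{xy}$ is real for some edge.
Let $\psi=\one$ and define $K'$ by
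$$
	(u,Ku)=(u,K'u)+c\,|u_x-u_y|^2 \; .
$$
Then $K'\one=0$, and the graph of $K'$ is obtained by deleting the edge.
Its phase variation $\Theta'$ equals $\Theta$ if $c>0$ and $\Theta-\pi$
if $c<0$.

Suppose that the new graph is connected. Then $n(K')\le\Theta'/\pi+1$ by
induction. If $c>0$, then $K\ge K'$ and $n(K)\le n(K')$. If $c<0$, then
$n(K)\le n(K')+1$ since $K-K'$ has rank one. Both cases give (\ref{claim}).

Suppose that the new graph has two components. By induction on each of them,
$n(K')\le\Theta'/\pi+2$. The indicator function $w$ of one component
satisfies $K'w=0$. The decomposition $\bC^N=\{u:u_x=u_y\}\oplus\bC w$ is
orthogonal for the forms of both $K$ and $K'$. These forms agree on the first
summand, and $(w,Kw)=c$. Hence $n(K)=n(K')-1$ if $c>0$ and
$n(K)=n(K')$ if $c<0$. Again (\ref{claim}) follows.

\medskip

Step 3. From now on $\psi=\one$ and no $c_{xy}$ is real. We can assume
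$n(K)\ge2$, and we show that we can even assume $n_0(K)\ge2$.
If $n_0(K)=1$, define $K_\tau$ for $\tau\ge0$ by
$$
	(u,K_\tau u):=(u,Ku)+\tau\sum_{{\rm edges}\;\{x,y\}}|u_x-u_y|^2 \; .
$$
Then $K_\tau\one=0$ and $c_{xy}$ is replaced by $c_{xy}+\tau$. These numbers
are not real, so the graph is unchanged, and $\Theta$ decreases.
The restriction of $K_\tau$ to $\one^\perp$ is invertible and has a negative
eigenvalue at $\tau=0$, and it is positive definite for large $\tau$.
Let $\tau$ be the first value at which it is singular. The eigenvalues are
continuous and increasing, so $n(K_\tau)=n(K)$ and $n_0(K_\tau)\ge2$.
It suffices to prove (\ref{claim}) for $K_\tau$.

\medskip

Step 4. Let $\varphi$ be a nonconstant vector in the kernel, and let
$\psi^t:=\one+t\varphi$, $t\in\bC$. The numbers
$$
	c_{xy}(t):=c_{xy}\,\overline{(1+t\varphi_x)}\,(1+t\varphi_y)
$$
are all nonreal on an open set of parameters $t$. Let $U$ be the component
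of this set containing $0$. For $t\in U$ the vector $\psi^t$ has no zero entry, and
$c_{xy}(t)$ has the same argument as
$$
	m_{xy}(t):=c_{xy}\,\frac{1+t\varphi_y}{1+t\varphi_x} \; .
$$
Each $m_{xy}$ maps $U$ holomorphically into the upper or the lower half plane.
Therefore
$$
	\theta(t):=\Theta(K,\psi^t)=\sum_{{\rm edges}\;\{x,y\}}\pm\,\im\log m_{xy}(t)
$$
is a bounded harmonic function on $U$.

There is an edge with $\varphi_x\neq\varphi_y$, and for this edge $m_{xy}$ is a
M\"obius transformation. So $U$ is mapped onto a bounded domain by a M\"obius
transformation. Let $t_0$ be a boundary point of $U$ different from
$\infty$ and from the finitely many points $-1/\varphi_x$. Then $\psi^{t_0}$ lies in
the kernel, it has no zero entry, and some $c_{xy}(t_0)$ is real. By Step 2,
$$
	\lim_{t\to t_0}\theta(t)=\Theta(K,\psi^{t_0})\ge\pi\big(n(K)-1\big) \; .
$$
For a bounded harmonic function on a bounded domain, finitely many boundary
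points can be ignored in the minimum principle (Lindel\"of's principle,
\cite[Lemma I.1.1]{GM}). Hence $\theta(0)\ge\pi(n(K)-1)$. $\;\;\Box$

\subsection{Metric graphs with a conserved current}

Let $G$ be a finite connected oriented graph with first Betti number $\beta$.
Loops and multiple edges are allowed. The edge $e$ is identified with an interval
$[0,\ell_e]$ and it carries a number $J_e>0$. We assume
{\it Kirchhoff's law}: at each vertex the sum of $J_e$ over the incoming edges
equals the sum over the outgoing ones. For continuous, piecewise smooth
functions $F:G\to\bC$ we set
\begin{equation}
	Q(F):=\sum_eJ_e\int_0^{\ell_e}\Big(|F'|^2+2\,\im(\bar FF')\Big)\rd s \; .
\label{Qdef}
\end{equation}

\begin{corollary}\label{metric}
Let $x_0$ be a vertex. The form $Q$ is negative definite on a space of functions
vanishing at $x_0$ whose dimension is at least $\frac1\pi\sum_e\ell_e-\beta$.
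\end{corollary}

{\it Proof.} After subdividing the edges we can assume that $G$ has no loops
or multiple edges and that $\ell_e<\pi$. With $v(s):=e^{is}F(s)$ the integrand
in (\ref{Qdef}) is $|v'|^2-|v|^2$. Given the values $u_x$ of $F$ at the
vertices, we define $F$ on the edges by solving $v''+v=0$. An edge $e$ from $x$ to
$y$ then contributes
$$
	\frac{J_e}{\sin\ell_e}\Big(\cos\ell_e\,\big(|u_x|^2+|u_y|^2\big)
	-2\,\re\big(e^{i\ell_e}\bar u_xu_y\big)\Big) \; .
$$
So $Q(F)=(u,Ku)$ for a Hermitian matrix with graph $G$ and
$K_{xy}=-J_ee^{i\ell_e}/\sin\ell_e$. The edge contributes $-iJ_e$ to $(K\one)_x$
and $iJ_e$ to $(K\one)_y$, hence $K\one=0$ by Kirchhoff's law.
Since $\Theta(K,\one)=\sum_e\ell_e$, Theorem \ref{sturm} gives
$n_-(K)\ge\frac1\pi\sum_e\ell_e-\beta$. Finally, the linear map
$u\mapsto u-u_{x_0}\one$ preserves $(u,Ku)$, so it is injective on a negative
subspace. $\;\;\Box$

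\section{Definitions and two lemmas}

\subsection{The operator and its total flux}\label{sec:def}

Let $M$ be a closed connected oriented surface of genus $g$ and let
$\Omega\subset M$ be open and connected, possibly $\Omega=M$. On $\Omega$ we
are given a Riemannian metric, a Hermitian line bundle with a unitary connection
$\nabla$, and a real potential $V$. These data are smooth, but no condition is
imposed on them at $\partial\Omega$. We omit the bundle from the notation for
spaces of sections. We assume that
$$
	q(\varphi):=\int_\Omega\big(|\nabla\varphi|^2+V|\varphi|^2\big) \; ,
	\qquad\varphi\in C_0^\infty(\Omega) \; ,
$$
is bounded from below, and $H$ is the self-adjoint operator defined by
its closure.

\begin{definition}\label{flux}
For a relatively compact open set $\Omega'\subset\Omega$, take the infimum of
$\frac1{2\pi}\int_M|B|$ over all smooth extensions of the bundle and the
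connection from $\Omega'$ to $M$. The {\bf total flux} $\Phi$ is the supremum of
these numbers over $\Omega'$.
\end{definition}

If $\Omega=M$, then $\Phi=\frac1{2\pi}\int_M|B|$ as before.

Near a point $p$ we always use a conformal coordinate $z$ centered at $p$ and a
unitary frame. A smooth section {\it vanishes to order at least $k$} at $p$
if it is $O(|z|^k)$. The principal part of $H$ is a multiple of
$\partial_z\partial_{\bar z}$. So if $(H-\lambda)\psi=0$ near $p$ and $\psi$
vanishes to order at least $k\ge1$, then its Taylor polynomial of degree $k$ is
harmonic:
\begin{equation}
	\psi=az^k+b\bar z^k+O(|z|^{k+1}) \; .
\label{taylor}
\end{equation}
We call $p$ a {\it regular zero of order $k$} if $|a|\ne|b|$. For $k=1$ this
is the same as a transversal zero.

We will use the unique continuation theorem \cite{Ar} in the following form.
A solution of a scalar second order equation with smooth coefficients, whose
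principal part is the Laplace-Beltrami operator, vanishes on a connected open
set if it vanishes on a nonempty open subset.

\subsection{Solutions with prescribed Taylor polynomials}

An eigenfunction may have irregular zeros, or whole nodal lines.
To remove them we give up the equation on a small open disk $D$ with
$\overline D\subset\Omega$. We fix $0\le\chi\in C_0^\infty(D)$, $\chi\not\equiv0$.
The next lemma is a variant of the Runge property, proved by the
usual duality argument \cite{La}.

\begin{lemma}\label{jets}
Suppose that $0$ is not in the essential spectrum of $H$.

(i) The operator $H+i\chi$ has a bounded inverse $R$. For $f\in C_0^\infty(D)$
the section $Rf$ is smooth and $HRf=0$ outside $D$.

(ii) Let $p_1,\ldots,p_r\in\Omega\setminus\overline D$ be distinct and let
$k_j\ge0$ be integers. Let $w$ be a smooth section such that $Hw$ vanishes to
order at least $k_j-1$ at $p_j$ (no condition if $k_j\le1$). Then there is
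$f\in C_0^\infty(D)$ such that $Rf-w$ vanishes to order at least $k_j+1$ at
every $p_j$.
\end{lemma}

{\it Proof.} (i) Since $\chi$ is relatively compact, $H+i\chi$ is a Fredholm
operator of index zero. If $(H+i\chi)\varphi=0$, then $\int\chi|\varphi|^2=0$,
so $\varphi=0$ by unique continuation. By elliptic regularity $R$ maps
$C_0^\infty(\Omega)$ continuously into $C^\infty(\Omega)$.

(ii) Let $T$ be a linear combination of derivatives of order at most $k_j$ at the
points $p_j$ such that $T(Rf)=0$ for all $f\in C_0^\infty(D)$. By finite
dimensional linear algebra it suffices to show $T(w)=0$. The distribution
$v(f):=T(Rf)$, $f\in C_0^\infty(\Omega)$, vanishes on $D$, and
\begin{equation}
	v\big((H+i\chi)\varphi\big)=T(\varphi) \; ,\qquad\varphi\in C_0^\infty(\Omega) \; .
\label{dual}
\end{equation}
So $v$ solves a homogeneous elliptic equation on the connected set
$\Omega\setminus\{p_1,\ldots,p_r\}$, and it vanishes there by unique continuation.
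An elliptic operator of second order raises the order of a nonzero distribution
supported at a point by exactly two. Hence $v$ has order at most $k_j-2$ at $p_j$,
and it is zero near $p_j$ if $k_j\le1$. We can assume that $w$ has compact support
disjoint from $\overline D$. Then (\ref{dual}) gives $T(w)=v(Hw)=0$. $\;\;\Box$

\subsection{Strips}

Let $X$ be a compact oriented surface with boundary. A {\it strip} is an embedded
rectangle $S\cong I\times[0,1]$, with a compact interval $I$, that meets
$\partial X$ exactly in $I\times\{0,1\}$. The arcs $\{\sigma\}\times[0,1]$ are its
{\it leaves}. The following lemma is a smooth version of the decomposition of a
flow into paths (cf. \cite{Sm}). It is the only place where the size of the
magnetic field enters.

\begin{lemma}\label{strips}
Let $\gamma$ be a smooth real one-form on $X$ whose pullback to $\partial X$
vanishes nowhere, and let $\ep>0$. There are finitely many disjoint strips $S_e$
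and $C^1$ functions $h_e$ from $S_e$ onto $[0,\ell_e]$, whose level sets are the leaves,
such that
\begin{equation}
	\gamma\ne0\quad\mbox{and}\quad\rd h_e=t\gamma\quad
	\mbox{on $S_e$, with a function $0<t\le1$,}
\label{sub}
\end{equation}
and
\begin{equation}
	\sum_e\ell_e\ge\frac12\Big(\int_{\partial X}|\gamma|-\int_X|\rd\gamma|\Big)-\ep \; .
\label{length}
\end{equation}
\end{lemma}

{\it Proof.} Choose a smooth area form $\omega$ on $X$. Define the vector field $Y$
and the function $b=b_+-b_-$ by $\omega(Y,\cdot)=\gamma$ and $\rd\gamma=b\,\omega$.
Then $Y$ is transversal to $\partial X$. Let $\Gamma$ be the union of the boundary
circles along which $Y$ points inward. Stokes' theorem gives
$\int_Xb\,\omega=\int_{\partial X}|\gamma|-2\int_\Gamma|\gamma|$, that is,
\begin{equation}
	\int_\Gamma|\gamma|-\int_Xb_-\,\omega
	=\frac12\Big(\int_{\partial X}|\gamma|-\int_X|\rd\gamma|\Big) \; .
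\label{stokes}
\end{equation}

We parametrize $\Gamma$ by $\sigma$ with $\rd\sigma=\gamma$. Let $P(\sigma,s)$ be
the trajectory of $Y$ starting at $\sigma$, up to the time $\tau(\sigma)\le\infty$
when it reaches $\partial X$ again. The map $P$ is injective, because no trajectory
can be continued backward from $\Gamma$. We have $\gamma(Y)=0$, and the Lie
derivative of $\gamma$ along $Y$ is $b\gamma$. Therefore
$$
	P^*\gamma=\rho\,\rd\sigma \; ,\qquad P^*\omega=\rho\,\rd s\wedge\rd\sigma \; ,
	\qquad\rho(\sigma,s):=\exp\int_0^sb\big(P(\sigma,s')\big)\rd s' \; .
$$
Let $m(\sigma):=\inf_s\rho(\sigma,s)$. From $\partial_s\rho=b\rho$ we get
$m(\sigma)\ge1-\int_0^{\tau(\sigma)}b_-\rho\,\rd s$, and the injectivity of $P$ yields
\begin{equation}
	\int_\Gamma m\,\rd\sigma\ge\int_\Gamma|\gamma|-\int_Xb_-\,\omega \; .
\label{mbound}
\end{equation}
It also yields $\int\!\!\int\rho\,\rd s\,\rd\sigma\le\int_X\omega<\infty$. Hence
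$m(\sigma)=0$ for almost every $\sigma$ with $\tau(\sigma)=\infty$.

By transversality the set $O:=\{\tau<\infty\}$ is open and $\tau$ is smooth on it.
So $m$ is continuous and positive on $O$. Choose finitely many disjoint
compact arcs $I_e\subset O$ such that the numbers $\ell_e:=\int_{I_e}m\,\rd\sigma$
have sum at least $\int_\Gamma m\,\rd\sigma-\ep$. Let $S_e$ be the union of the
trajectories starting in $I_e$, and let $h_e(P(\sigma,s))$ be the integral of $m$
from the initial point of $I_e$ to $\sigma$. Then (\ref{sub}) holds with $t=m/\rho$,
and (\ref{length}) follows from (\ref{stokes}) and (\ref{mbound}). $\;\;\Box$

\section{Magnetic Courant-Cheng theorem}

We keep the setting of Section \ref{sec:def}. Let $\lambda$ be an eigenvalue of $H$
below the essential spectrum. Let $\nu$ be the number of eigenvalues strictly
below $\lambda$, counted with multiplicity. If $\lambda=\lambda_n$, then $\nu\le n-1$.

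\begin{theorem}\label{main}
Suppose that an eigenfunction $\psi\ne0$ with eigenvalue $\lambda$ vanishes to orders
at least $k_1,\ldots,k_r\ge1$ at the distinct points $p_1,\ldots,p_r\in\Omega$, where
$r\ge1$. Then
\begin{equation}
	\sum_{j=1}^r(k_j-1)\le\nu-1+2g+\Phi \; .
\label{maineq}
\end{equation}
\end{theorem}

\begin{corollary}\label{mult}
The multiplicity of $\lambda$ is at most $2\nu+4g+2[\Phi]+1$. If $g=0$ and $\Phi<1$,
then a ground state below the essential spectrum is nondegenerate and has no zeros.
\end{corollary}

{\it Proof.} Fix $p\in\Omega$ and let $E_k$ be the space of eigenfunctions vanishing
to order at least $k$ at $p$. Then $\dim E_0/E_1\le1$, and
$\dim E_k/E_{k+1}\le2$ by (\ref{taylor}). Theorem \ref{main} with $r=1$ shows that
$E_{k+1}=\{0\}$ for $k=\nu+2g+[\Phi]$. If $\nu=g=[\Phi]=0$, this says $E_1=\{0\}$ for
every $p$. $\;\;\Box$

\medskip

The threshold $\Phi<1$ is optimal, since the uniform field with one flux quantum
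on the round sphere has a doubly degenerate ground state.

Next we specialize to the plane. Let $\Omega=\bR^2\setminus\{z_1,\ldots,z_l\}$ and
consider the field $\mu=B(x)\rd x+\sum_j\mu_j\delta_{z_j}$ with
$B\in C^\infty(\Omega)\cap L^1(\bR^2)$. Let $A$ be a smooth vector potential on
$\Omega$ whose circulation along each positively oriented simple closed curve is the
$\mu$-measure of its interior. As in \cite{EV}, the reduced field $\mu^*$ is obtained
by shifting each $\mu_j$ into $[-\pi,\pi)$ by a multiple of $2\pi$.

\begin{corollary}\label{plane}
Theorem \ref{main} and Corollary \ref{mult} hold for the Friedrichs extension of
$(-i\nabla+A)^2+V$ from $C_0^\infty(\Omega)$, with $g=0$ and with $\Phi$ replaced by
$$
	\frac1{2\pi}|\mu^*|(\bR^2)+{\rm dist}\Big(\frac1{2\pi}\mu(\bR^2),\bZ\Big) \; .
$$
\end{corollary}

{\it Proof.} Take $M=\bR^2\cup\{\infty\}$ and remove small disks around the points
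$z_j$ and $\infty$. Suppose that the circulation along the boundary of such a disk
has distance $\kappa$ from $2\pi\bZ$. We cut off the field in a thin collar inside
the disk, and add a bump of one sign which makes the flux through the disk congruent
to the circulation. This extends the connection over the disk, with $\int|B|$
arbitrarily close to $\kappa$. As the disks shrink, $\kappa$ tends to
$|\mu^*(\{z_j\})|$ and ${\rm dist}(\mu(\bR^2),2\pi\bZ)$, respectively. $\;\;\Box$

\medskip

{\it Remark.} If $V-\lambda\ge-C(1+|x|)^{-4}$, then $\lambda$ need not lie below the
essential spectrum in Corollary \ref{plane}. Indeed, the kinetic energy is
conformally invariant, so the form of $H-\lambda$ is a magnetic Schr\"odinger
form for the round metric as well, with a potential that is bounded from below. The
new operator has compact resolvent by the diamagnetic inequality. It has $\nu$
negative eigenvalues, and its kernel contains that of $H-\lambda$. This covers the
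Aharonov-Casher zero modes of smooth, compactly supported fields.

\bigskip

Theorem \ref{main} will be deduced from a statement on closed surfaces in which the
equation may fail on the disk $D$. Let $0\le\zeta\le1$ be a smooth function that equals
$1$ near $\overline D$. For a smooth section $\psi$ without zeros on $\supp\zeta$ we set
$$
	\alpha:=\im\frac{\nabla\psi}{\psi} \; ,\qquad
	\delta(\psi):=\frac1{2\pi}\int|\rd\zeta\wedge\alpha| \; .
$$
The form $\alpha$ is defined wherever $\psi\neq0$, and there $\rd\alpha=B$.

\begin{proposition}\label{closed}
Let $\Omega=M$ and let $H$ have $\nu$ negative eigenvalues. Let $\psi$ be a smooth
section without zeros on $\supp\zeta$ such that $H\psi=0$ outside $D$. If $\psi$
vanishes to orders at least $k_1,\ldots,k_r\ge1$ at distinct points
$p_1,\ldots,p_r$, $r\ge1$, then
$$
	\sum_{j=1}^r(k_j-1)\le\nu-1+2g+\Phi+\delta(\psi) \; .
$$
\end{proposition}

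{\it Proof.} Step 1. We show that one can assume that $p_j$ is a regular zero of order
$k_j$, and that all other zeros are regular of order one. Since $\delta(\psi)$
is continuous under $C^1$-small perturbations, it suffices to approximate $\psi$
by such solutions.

We have $Hz^k=O(|z|^{k-1})$. So Lemma \ref{jets} provides a solution $\varphi$ outside
$D$ with $\varphi=z^{k_j}+O(|z|^{k_j+1})$ at each $p_j$. After adding a generic small
multiple of $\varphi$ to $\psi$, every $p_j$ is regular of order $k_j$. Hence
$|\psi|\ge c|z|^{k_j}$ on a small open disk $U_j$ around $p_j$.
Let $U_0$ be an open neighborhood of $\supp\zeta$ on which $|\psi|$ is bounded away
from zero, and let $Z$ be the complement of $U_0\cup\ldots\cup U_r$.

For any $x\in Z$, Lemma \ref{jets} provides a solution outside $D$ that is nonzero at
$x$ and vanishes to order at least $k_j+1$ at every $p_j$. By compactness, finitely
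many such solutions $\varphi_l$ have no common zero on $Z$. By the parametric
transversality theorem, $\psi+\sum_ls_l\varphi_l$ has only transversal zeros on $Z$ for
almost all complex coefficients $s_l$. For small coefficients it has no zero in $U_0$,
and its only zero in $U_j$ is the regular zero $p_j$.

The additional zeros are finite in number and they do not change $\sum(k_j-1)$.
So from now on $p_1,\ldots,p_r$ are all the zeros of $\psi$, and they are regular.

\medskip

Step 2. Let $X$ be the compact surface obtained from $M$ by replacing each $p_j$ by
the circle of directions at $p_j$. Polar coordinates $z=\varrho e^{i\phi}$,
$\varrho\ge0$, are smooth coordinates on $X$ near this circle. The Euler
characteristic of $X$ is $2-2g-r$.

Near a boundary circle $\psi=\varrho^kw$, where $w$ is smooth on $X$ and
$w=ae^{ik\phi}+be^{-ik\phi}\neq0$ for $\varrho=0$. Hence $\alpha=\im(\rd w/w)+A$ is
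smooth on $X$. Its pullback to the circle is
$$
	\frac{k(|a|^2-|b|^2)}{|ae^{ik\phi}+be^{-ik\phi}|^2}\,\rd\phi \; ,
$$
which vanishes nowhere and has integral $\pm2\pi k$.

We define the current
$$
	J:=|\psi|^2*\alpha=*\,\im(\bar\psi\,\nabla\psi) \; ,
$$
where $*$ is the Hodge operator of $M$. Since $V$ is real and $H\psi=0$, the form
$J$ is closed outside $D$. From $*\rd\varrho=\varrho\,\rd\phi$,
$*\rd\phi=-\rd\varrho/\varrho$ and $|\psi|^2=\varrho^{2k}|w|^2$ we see that $J$ is
smooth on $X$ and vanishes on $\partial X$.

\medskip

Step 3. We apply Lemma \ref{strips} to $\gamma:=(1-\zeta)\alpha$. Here
$\int_{\partial X}|\gamma|=2\pi\sum_jk_j$ and
$\int_X|\rd\gamma|\le2\pi(\Phi+\delta(\psi))$, so
\begin{equation}
	\frac1\pi\sum_e\ell_e\ge\sum_jk_j-\Phi-\delta(\psi)-\ep \; .
\label{total}
\end{equation}
The strips avoid a neighborhood of $\overline D$, because $\gamma=0$ there.
On each strip $\rd h_e=t\alpha$ with a new function $0<t\le1$.

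We define an oriented graph $G$. Its vertices are the components of the closure of
$X\setminus\bigcup_eS_e$. The strip $S_e$ gives an edge of length $\ell_e$, going from
the component that contains the leaf $h_e=0$ to the one that contains the leaf
$h_e=\ell_e$. The functions $h_e$ define a Lipschitz map $h$ from $X$ onto $G$ which
collapses each component to its vertex. In particular, $G$ is connected.
Let $x_0$ be the component containing $\overline D$.

Let $G$ have $N$ vertices and $E$ edges. Each component is a connected surface with
nonempty boundary, so its Euler characteristic is at most $1$. Attaching a strip
lowers the Euler characteristic by $1$. Hence $2-2g-r\le N-E$, that is,
\begin{equation}
	\beta=E-N+1\le r+2g-1 \; .
\label{betti}
\end{equation}

\medskip

Step 4. On a strip $J$ is closed and it vanishes at both ends of the leaves. By Stokes'
theorem its integral is the same along all leaves of $S_e$. So there is a constant
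$J_e$ such that
\begin{equation}
	\int_{S_e}f(h_e)\,\rd h_e\wedge J=J_e\int_0^{\ell_e}f(s)\,\rd s
\label{coarea}
\end{equation}
for every bounded measurable $f$. Moreover, $J_e>0$ because
\begin{equation}
	\rd h_e\wedge J=t\,|\psi|^2|\alpha|^2\,\rd{\rm vol} \; .
\label{positive}
\end{equation}

These numbers satisfy Kirchhoff's law. Indeed, let $F$ be linear on the edges of $G$,
equal to $1$ at a vertex $x\ne x_0$ and equal to $0$ at all other vertices.
Then $u:=F\circ h$ vanishes near $\overline D$, so $\int_X\rd u\wedge J=0$ by Stokes'
theorem. By (\ref{coarea}) this is Kirchhoff's law at $x$. The law at $x_0$ follows
by summing over the other vertices.

\medskip

Step 5. Let $F$ be a continuous, piecewise smooth function on $G$ with $F(x_0)=0$, and
let $u:=F\circ h$. Near a zero we have $|\rd u|\le C/\varrho$ and $|\psi|\le C\varrho$.
So $u\psi$ and $|u|^2\psi$ belong to $H^1(M)$. We test the equation $H\psi=0$, which
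holds on the support of $u$, with $|u|^2\psi$ and subtract the real part from
$q(u\psi)$. The result is
$$
	q(u\psi)=\int_M|\psi|^2\Big(|\rd u|^2
	+2\big\langle\alpha,\im(\bar u\,\rd u)\big\rangle\Big) \; .
$$
The integrand vanishes outside the strips. On a strip $\rd u=tF'\alpha$, and since
$t^2\le t$ the integrand is
$$
	|\psi|^2|\alpha|^2\Big(t^2|F'|^2+2t\,\im(\bar FF')\Big)
	\le t\,|\psi|^2|\alpha|^2\Big(|F'|^2+2\,\im(\bar FF')\Big) \; .
$$
By (\ref{coarea}) and (\ref{positive}) we obtain $q(u\psi)\le Q(F)$, with $Q$ from
(\ref{Qdef}). Thus the linear map $F\mapsto u\psi$ sends the space of
Corollary \ref{metric} injectively to a space on which $q$ is negative definite.
By the min-max principle, (\ref{total}) and (\ref{betti}),
$$
	\nu\ge\frac1\pi\sum_e\ell_e-\beta
	\ge\sum_j(k_j-1)+1-2g-\Phi-\delta(\psi)-\ep \; .
$$
Since $\ep>0$ is arbitrary, the proposition follows. $\;\;\Box$

\bigskip

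{\it Proof of Theorem \ref{main}.} Step 1. We can assume $\lambda=0$ and $\Phi<\infty$.
Choose a point where $\psi\neq0$. Let $D$ be the disk of small radius $\varrho$ around it,
and let $\zeta$ be supported in the disk of radius $2\varrho$, with
$|\rd\zeta|\le C/\varrho$. Since $\alpha$ is smooth near this point,
$\delta(\psi)=O(\varrho)$. Given $\ep>0$, we fix $\varrho$ so that $\delta(\psi)<\ep$.
If $\Omega=M$, then Proposition \ref{closed} gives (\ref{maineq}) up to $\ep$,
which suffices. In the remaining steps $\Omega\ne M$.

\medskip

Step 2. We approximate $H$ by operators on $M$. Let $\Omega_l$ be an increasing
sequence of relatively compact open sets exhausting $\Omega$, all containing
$\supp\zeta$ and the points $p_j$. Choose smooth real functions $\xi_l,\eta_l$ on $M$
with $\xi_l^2+\eta_l^2=1$, $\xi_l\in C_0^\infty(\Omega)$ and $\xi_l=1$ near
$\overline\Omega_l$. We extend all data smoothly from a neighborhood of $\supp\xi_l$
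to $M$, with total flux at most $\Phi+\ep$. To the extended potential $\widetilde V$ we
add a smooth function $W_l\ge0$ that vanishes on $\Omega_l$ and satisfies
$$
	W_l\ge|\rd\xi_l|^2+|\rd\eta_l|^2-\widetilde V\eta_l^2 \; .
$$
This is possible, as the right hand side vanishes near $\overline\Omega_l$.
Let $H_l$ be the resulting operator on $M$ and $q_l$ its form. On $\Omega_l$ it agrees
with $H$. The IMS localization formula \cite{CFKS} gives
\begin{equation}
	q_l(\varphi)\ge q(\xi_l\varphi) \; ,\qquad\varphi\in C^\infty(M) \; .
\label{ims}
\end{equation}
In particular, $H_l$ has at most $\nu$ negative eigenvalues.

\medskip

Step 3. Let $R$ and $R_l$ be the inverses of $H+i\chi$ and $H_l+i\chi$. We claim that
$R_lf\to Rf$ locally smoothly on $\Omega$ for every $f\in C_0^\infty(D)$.
Let $w_l:=\xi_lR_lf$. Then $(H+i\chi)w_l=f$ on $\Omega_l$, and (\ref{ims}) gives
$$
	q(w_l)\le q_l(R_lf)=\re(R_lf,f)\le\|w_l\|\,\|f\| \; .
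$$
Suppose that $\|w_l\|\to\infty$ along a subsequence. Then $\hat w_l:=w_l/\|w_l\|$ is
bounded in the form domain of $H$ and $\limsup q(\hat w_l)\le0$. Every weak limit point
lies in the kernel of $H+i\chi$, so $\hat w_l\to0$ weakly. This is impossible, since
the bottom of the essential spectrum is positive. Hence $w_l$ is bounded in the form
domain, and its only weak limit point is $Rf$. The claim follows from interior
elliptic estimates.

\medskip

Step 4. For a smooth section $\varphi$ let $T\varphi$ be the collection of its Taylor
polynomials of degree $k_j-1$ at the points $p_j$. Let ${\cal T}$ be the finite
dimensional space of all $T\varphi$ such that $H\varphi=0$ near these points.
By Lemma \ref{jets} there is a subspace ${\cal F}\subset C_0^\infty(D)$ such that
$TR:{\cal F}\to{\cal T}$ is bijective. The maps $TR_l:{\cal F}\to{\cal T}$ converge
to it by Step 3, so their inverses exist and are uniformly bounded for large $l$.

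We have $\psi=R(i\chi\psi)$, hence $TR_l(i\chi\psi)\to T\psi=0$. Therefore there are
$f_l\to0$ in ${\cal F}$ such that
$$
	\psi_l:=R_l(i\chi\psi-f_l)
$$
satisfies $T\psi_l=0$. Thus $\psi_l$ vanishes to order at least $k_j$ at $p_j$, and
$H_l\psi_l=0$ outside $D$. Since $\psi_l\to\psi$ locally smoothly, for large $l$ it has no
zero on $\supp\zeta$ and $\delta(\psi_l)<\ep$. Proposition \ref{closed}, applied to
$H_l$ and $\psi_l$, gives (\ref{maineq}) up to $2\ep$. $\;\;\Box$

\section{Examples with equality}

Take the round sphere with a uniform field of $d\ge1$ flux quanta and $V=0$. The ground
states correspond to the polynomials of degree at most $d$, and $z^d$ gives equality
in (\ref{maineq}). On the flat torus $(\bR/2\pi\bZ)^2$ with antiperiodic
conditions in both directions we have $\Phi=0$ and $g=1$. The ground state
$\sin(x_1/2)\sin(x_2/2)$ has a zero of order two, again with equality.
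We now show that equality occurs throughout the spectrum.

\begin{proposition}\label{sharp}
Let $\nu\ge0$ and $m\ge0$ be integers, with $\nu$ odd if $m=0$. There is an operator $H$
on the sphere with $[\Phi]=m$ and with exactly $\nu$ negative eigenvalues, whose
kernel contains a section with zeros of orders $k_1,k_2\ge1$ such that
$$
	(k_1-1)+(k_2-1)=\nu-1+[\Phi] \; .
$$
\end{proposition}

{\it Proof.} Fix integers $k\ge1$, $d\ge0$ and a number $s\in(0,1)$, $s\ne\frac12$.
We identify the sphere without its poles conformally with the cylinder
$\bR\times S^1$, with coordinates $(t,\phi)$. Let $a(t)$ be a smooth function with
$$
	a=0\;\;\mbox{for}\;\;t\le-T-1 \; ,\qquad a=-s\;\;\mbox{for}\;\;|t|\le T \; ,\qquad
	a=d\;\;\mbox{for}\;\;t\ge T+1 \; ,
$$
which is monotone on the two remaining intervals. The connection
$\nabla=\rd-ia\,\rd\phi$ extends smoothly to a line bundle over the sphere, and
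$\Phi=d+2s$. Let $w\ge0$ be smooth and supported in $[-\ep,\ep]$, with $\int w=1$.
We define $V$ by $V\rd{\rm vol}=-c\,w(t)\,\rd t\,\rd\phi$, where $c>0$ will be chosen below.

The form $q$ decomposes over the sections $u(t)e^{ij\phi}$, $j\in\bZ$. Up to a factor
$2\pi$, its $j$-th component is
$$
	\int_\bR\Big(|u'|^2+(j-a)^2|u|^2\Big)\rd t-c\int_\bR w|u|^2\rd t \; .
$$
Let $c_j$ be the infimum of the first integral under the constraint $\int w|u|^2=1$.
The $j$-th component takes negative values if and only if $c_j<c$. If $c\ep\le1$, then it
is nonnegative on functions with $u(0)=0$, so it has at most one negative direction.

As $\ep\to0$, the constraint becomes $|u(0)|=1$. Comparing with the Neumann and Dirichlet
problems on $[-T,T]$, we see that the limit points of $c_j$ lie between
$2\kappa\tanh\kappa T$ and $2\kappa\coth\kappa T$, where $\kappa=|j+s|$.
So each $c_j$ is as close to $2|j+s|$ as we wish if $T$ is large and $\ep$ is small.

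We choose $c:=c_{-k}$. Since $(k+a)^2\ge(k-s)^2>0$, this infimum is attained.
The minimizer is a nonzero multiple of $e^{kt}$ near $t=-\infty$ and of $e^{-(k+d)t}$ near
$t=+\infty$. It gives an element of the kernel with zeros of orders $k$ and $k+d$ at
the poles.

If $j\le-k$ or $j\ge k+2d$, then $(j-a)^2\ge(k+a)^2$, hence $c_j\ge c$.
For the finitely many other indices we have $|j+s|\ne k-s$. So for large $T$ and small
$\ep$ the inequality $c_j<c$ holds exactly when $|j+s|<k-s$, that is, when $-k<j<k-2s$.
Therefore
$$
	\nu=2k-1-[2s] \; ,\qquad[\Phi]=d+[2s] \; ,
$$
and $(k-1)+(k+d-1)=\nu-1+[\Phi]$. The choice $s=\frac14$ gives all odd $\nu$ with
$m\ge0$, and $s=\frac34$ gives all even $\nu$ with $m\ge1$. $\;\;\Box$

\end{document}
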